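\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CR}{\mathcal R}
\newcommand{\CT}{\mathcal T}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\Ho}{\operatorname{H}}
\newcommand{\Ham}{\operatorname{Ham}}
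\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\s}{\operatorname{c}}
\newcommand{\id}{\mathit{id}}
\newcommand{\pt}{\mathit{pt}}
\newcommand{\eps}{\epsilon}
\newcommand{\ugamma}{\underline{\gamma}}

\begin{document}

\title[The spectral norm of the iterates]{On the spectral norm of the iterates of a Hamiltonian diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D40, 37J11, 55R80}
\keywords{Spectral norm, Hofer norm, equivariant Floer homology, homological stability}

\begin{abstract}
Let $M^{2n}$ be a closed weakly monotone symplectic manifold on which no spherical class has both positive area and positive Chern number. We prove that $\gamma(\varphi^k)\geq\gamma(\varphi)/(16n+1)$ for every Hamiltonian diffeomorphism $\varphi$ of $M$ and every $k\geq 1$. This establishes the $\gamma$-rigidity conjecture for weakly monotone manifolds, and answers Polterovich's question on the Hofer norm of the iterates in all dimensions.
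\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that on a large class of closed symplectic manifolds $M^{2n}$, including all symplectically aspherical ones, the spectral norm over $\Q$ satisfies
\begin{equation}\label{eq:intro}
\gamma\big(\varphi^k\big)\geq\frac{\gamma(\varphi)}{16n+1}
\end{equation}
for every Hamiltonian diffeomorphism $\varphi$ and every $k\in\N$.

Set $\ugamma(\varphi)=\liminf_{k\to\infty}\gamma(\varphi^k)$. A map with $\ugamma(\varphi)=0$ is called $\gamma$-rigid, or a \emph{$\gamma$-approximate identity}. Elements of Hamiltonian torus actions have this property, and so do pseudo-rotations of $\CP^n$, \cite{GG}. In the opposite direction, \c{C}ineli, Ginzburg and G\"urel proved that on any closed $M$ the function $\ugamma$ has a positive lower bound near each point of a $C^\infty$-open and dense subset of $\Ham(M,\omega)$; see \cite[Thm.\ 3.3]{CGG}. They also predicted that genericity is unnecessary under the following condition:
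\begin{equation}\label{N}\tag{N}
\text{there is no $A\in\pi_2(M)$ with $\omega(A)>0$ and $c_1(A)>0$.}
\end{equation}

\begin{Conjecture}[Part (i) of the conjecture in \cite{CGG}]
If $M$ satisfies \eqref{N}, then the identity is the only $\gamma$-approximate identity of $M$.
\end{Conjecture}

This is known as the $\gamma$-rigidity conjecture. For aspherical $M$ and the Hofer norm, the question is due to Polterovich and arose from \cite{Po}, where maps of finite order were ruled out. Finite order is now excluded much more generally, \cite{AtS, BSWX}. Shelukhin and Wilkins bounded from below the Hofer norm and the integral spectral norm of the \emph{prime} iterates; their work is unpublished and is described in \cite{AlS, Sh}. Building on it, Shelukhin excluded continuous actions of the $p$-adic integers on aspherical manifolds, \cite{Sh}. Most recently, Alizadeh and Shelukhin proved the conjecture for surfaces of positive genus, and for autonomous flows on symplectically hyperbolic manifolds, \cite{AlS}. To our knowledge, it has remained open for every manifold of dimension at least four, for instance for the standard torus $\mathbb T^4$.

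Condition \eqref{N} holds exactly when $\omega|_{\pi_2(M)}=0$, or $c_1|_{\pi_2(M)}=0$, or $M$ is negative monotone. We prove \eqref{eq:intro}, and hence the conjecture, in the first two cases without further assumptions, and in the third case when the minimal Chern number is at least $n-2$. In particular, the conjecture holds when $\dim M\leq 6$. We do not prove it for negative monotone manifolds with smaller minimal Chern number; see Remark \ref{rmk:hyp}.

Let us outline the argument. Take a large prime $p=1+mk$ and set $d=2n(p-1)$. In the $\Z/p$-equivariant Floer homology of $\varphi^p$, consider the product of $[M]$ with a generator of $\Ho_d(B\Z/p)$. The action level of this class is at least roughly $p$ times the spectral invariant of $\varphi$. This lower bound is the mechanism of Shelukhin and Wilkins, and it rests on the equivariant pair-of-pants product of \cite{Se:pants, SZ, Wi}. The use of large primes in an arithmetic progression to obtain results over $\Q$ is borrowed from \cite{Sh}.

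To bound the same level from above, one has to kill $d$ successive obstructions. The distance from $\varphi^p$ to $\varphi$ is at most $m\gamma(\varphi^k)$, and so the obvious cost of each step is of order $m\gamma(\varphi^k)$. This is useless as $p\to\infty$. The new point of the paper is that the cost per step can be reduced to $4\gamma(\varphi^k)$. The Floer complexes of $\varphi$ and $\varphi^p$ are compared by means of cylinders with $m$ additional punctures. By homological stability for configuration spaces, \cite{Mc, Seg}, an $r$-dimensional cycle of such cylinders is homologous to one in which all but $2r$ of the punctures stand still. Proposition \ref{prop:alg} converts this fact into an action estimate.

\section{Preliminaries and notation}\label{sec:prelim}

Throughout, $(M^{2n},\omega)$ is closed and connected, satisfies \eqref{N}, and is \emph{weakly monotone}: no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\leq c_1(A)<0$. These are precisely the manifolds listed in the introduction. We use the classical Floer theory of \cite{HS, MS}, which is defined over $\Z$, with one fixed generic compatible almost complex structure $J$. Under our assumptions, non-constant $J$-holomorphic spheres can exist only if $c_1|_{\pi_2(M)}=0$, and they sweep out a set of codimension at least four. A Hamiltonian $H\colon S^1\times M\to\R$, where $S^1=\R/\Z$, is called \emph{regular} if $(H,J)$ is a regular pair in the sense of \cite{HS}. Such Hamiltonians are $C^\infty$-dense.

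Our sign convention is $i_{X_H}\omega=-dH$. The action of a capped orbit is $\CA=\int H_t\,dt-\int\omega$, and the action of a chain is the largest action of its terms. The differential does not increase $\CA$. We denote by $\Lambda$ the graded Novikov ring over the ground field, with monomials $q^A$, $A\in\pi_2(M)/(\ker\omega\cap\ker c_1)$. Thus $\deg q^A=-2c_1(A)$ and $\CA(q^A)=-\omega(A)$. Non-zero homogeneous elements of $\Lambda$ are invertible. Condition \eqref{N} reads
\begin{equation}\label{eq:N}
\deg q^A>0\quad\Longrightarrow\quad\CA(q^A)\leq 0 .
\end{equation}
We grade $\HF_*(H)\cong\QH_*=\Ho_{*+2n}(M)\otimes\Lambda$ so that $[M]$ has degree $0$ and $[\pt]$ has degree $-2n$. Products then have degree zero.

For an integer $j\neq0$, set $H^{(j)}_t=jH_{jt}$. If $H$ generates $\varphi=\varphi_H$, then $H^{(j)}$ generates $\varphi^j$. We write $\bar H=H^{(-1)}$. The spectral invariant of $a\in\QH_*$ is denoted by $\s(a,H)$ over $\Q$ and by $\s_p(a,H)$ over $\F_p$, and $a$ is omitted when $a=[M]$. These invariants are $1$-Lipschitz in $H$ for the $C^0$-norm, and $\s(a*b,H)\leq\s(a,H)+\CA(b)$. The \emph{spectral norm} is
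\[
\gamma(\varphi)=\inf\{\s(H)+\s(\bar H)\mid\varphi_H=\varphi\}.
\]
It is a non-degenerate norm, bounded above by the Hofer norm $\|\cdot\|_H$; see \cite{MS, Oh}. The following facts are well known, at least for aspherical $M$.

\begin{Lemma}\label{lem:std}
For every Hamiltonian $H$:
\begin{itemize}
\item[(i)] $\gamma(\varphi_H)=\s(H)+\s(\bar H)$;
\item[(ii)] $\s(H)\leq-\s([\pt],\bar H)$;
\item[(iii)] $\limsup_{p\to\infty}\s_p(a,H)\leq\s(a,H)$ for $a=[M]$ and $a=[\pt]$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) Passing to another Hamiltonian with the same time-one map replaces $\s(H)+\s(\bar H)$ by $\s(S,H)+\s(S^{-1},\bar H)$, where $S\in\QH_*$ is a Seidel element, which is homogeneous and invertible. By symmetry, it suffices to check that $\CA(S)+\CA(S^{-1})=0$. All holomorphic spheres have $c_1=0$, so the quantum product respects the grading of $\Ho_*(M)$. Hence $S=\mu([M]+S')$ and $S^{-1}=\mu^{-1}([M]+S'')$, where $\mu\in\Lambda$ and $S',S''\in\Ho_{<2n}(M)\otimes\Lambda$ have degree zero. By \eqref{eq:N}, $S'$ and $S''$ have non-positive action. Thus $\CA(S)=\CA(\mu)=-\CA(S^{-1})$.

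(ii) By Poincar\'e duality, \cite{EP, Us:dual}, $\s(H)=-\inf\s(b,\bar H)$, where $b\in\QH_{-2n}$ ranges over the classes with a non-zero coefficient at $[\pt]q^0$. It suffices to write $[\pt]=a*b$ with $\CA(a)\leq0$. If $c_1|_{\pi_2(M)}=0$, then $b=\mu[\pt]$ with $\CA(\mu)\geq0$, and we take $a=\mu^{-1}[M]$. Otherwise the quantum product is the intersection product. Let $b_Aq^A$ be the term of $b$ for which $b_A$ has the largest dimension, and choose $a_0$ with $a_0\cap b_A=[\pt]$. Then $a=a_0q^{-A}$ works, by \eqref{eq:N}.

(iii) We may assume that $H$ is regular. Let $\alpha$ be an integral cycle representing $a$, and let $\delta>0$. There is a rational chain $\alpha'$ with $\CA(\alpha-\partial\alpha')<\s(a,H)+\delta$. This inequality persists when we discard the terms of $\alpha'$ with action below $\s(a,H)$. What remains is a finite sum, which can be reduced modulo every large $p$.
\end{proof}

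\section{Main results}\label{sec:results}

\begin{Theorem}\label{thm:main}
Let $M^{2n}$ be a closed weakly monotone symplectic manifold satisfying \eqref{N}. Then, for every Hamiltonian $H$ with time-one map $\varphi$ and every $k\in\N$,
\begin{equation}\label{eq:c}
\s(H)\leq\frac1k\s\big(H^{(k)}\big)+8n\,\gamma\big(\varphi^k\big).
\end{equation}
Consequently,
\begin{equation}\label{eq:gamma}
\gamma(\varphi)\leq\Big(16n+\frac1k\Big)\gamma\big(\varphi^k\big).
\end{equation}
\end{Theorem}

Inequality \eqref{eq:gamma} is the sum of the inequalities \eqref{eq:c} for $H$ and $\bar H$, by Lemma \ref{lem:std}(i). We prove \eqref{eq:c} in Section \ref{sec:proofs}. No non-degeneracy is required of $\varphi$.

\begin{Corollary}\label{cor:local}
Let $M$ be as in Theorem \ref{thm:main} and let $\varphi\neq\id$. Then $\ugamma(\varphi)\geq\gamma(\varphi)/(16n)>0$. Moreover,
\[
\big\|\psi^k\big\|_H\geq\gamma\big(\psi^k\big)>\frac{\gamma(\varphi)}{32n+2}
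\]
for all $k\in\N$ and all $\psi$ with $\gamma(\psi\varphi^{-1})<\gamma(\varphi)/2$.
\end{Corollary}

\begin{proof}
Apply \eqref{eq:gamma} to $\varphi$ and to $\psi$, noting that $\gamma(\psi)>\gamma(\varphi)/2$.
\end{proof}

Thus, for these manifolds, the open and dense set in \cite[Thm.\ 3.3]{CGG} can be taken to be all of $\Ham(M,\omega)\setminus\{\id\}$. The lower bound is explicit, and it is locally uniform in the spectral and Hofer topologies, not just in the $C^\infty$-topology. The Hofer estimate answers Polterovich's question.

The result also extends to Hamiltonian homeomorphisms, i.e., to the $C^0$-closure of $\Ham(M,\omega)$ in the homeomorphism group.

\begin{Corollary}\label{cor:C0}
Let $M$ be closed and symplectically aspherical, and let $\varphi\neq\id$ be a Hamiltonian homeomorphism. Then the iterates $\varphi^k$, $k\neq0$, avoid a $C^0$-neighborhood of the identity.
\end{Corollary}

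\begin{proof}
By \cite{BHS}, $\gamma$ extends to a $C^0$-continuous non-degenerate norm on the group of Hamiltonian homeomorphisms. By continuity, \eqref{eq:gamma} holds on this group. So the iterates avoid the open set $\{\gamma<\gamma(\varphi)/(16n+1)\}$.
\end{proof}

In particular, this group has no non-trivial compact subgroups, which recovers the main theorem of \cite{Sh}.

\section{Proofs and further remarks}\label{sec:proofs}

Section \ref{sec:alg} contains the algebraic core of the argument, and Section \ref{sec:cyl} describes the category to which it is applied. In Section \ref{sec:pf} we state what is needed from Floer theory and deduce Theorem \ref{thm:main}. That statement is proved in Section \ref{sec:floer}.

\subsection{Inverting a stabilization map}\label{sec:alg}

Complexes are homologically graded over a field, and $[1]$ raises degrees by one. A \emph{filtered complex} is a complex with a function $\CA$, equal to $-\infty$ only at zero, whose sublevel sets are subcomplexes. A linear map \emph{has shift $\leq\eps$} if it increases $\CA$ by at most $\eps$. An \emph{$\eps$-equivalence} is a chain map of shift $\leq0$ with a homotopy inverse such that the inverse and both homotopies have shift $\leq\eps$.

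Let $\CR$ be a dg category with objects $0,\ldots,m$, and write $\CR(a,b)$ for the morphisms from $a$ to $b$. We assume that $\CR(a,b)$ lies in non-negative degrees, that it vanishes for $a>b$, and that $\CR(m,m)$ lies in degree zero. We are also given morphisms $x_b\in\CR(b,b+1)$ of degree zero with the following stability property:
\begin{itemize}
\item[(S)] for $a\leq b<m$, the cone of the map $\CR(a,b)\to\CR(a,b+1)$ given by composition with $x_b$ has no homology in degrees $\leq(b-a)/2$.
\end{itemize}
A \emph{filtered $\CR$-module} is a dg functor $V$ from $\CR$ to filtered complexes such that all morphisms act with shift $\leq0$.

\begin{Proposition}\label{prop:alg}
Let $V$ be a filtered $\CR$-module on which every $x_b$ acts as an $\eps$-equivalence, where $\eps\geq0$. Let $\tau(r)$, $r\geq0$, be real numbers with $\tau(r+1)\geq\tau(r)+4\eps$, and set $\tau(r)=-\infty$ for $r<0$. Consider the subcomplex $U\subset V(0)$ given by
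\[
U_r=\{v\in V(0)_r\mid\CA(v)\leq\tau(r),\ \CA(\partial v)\leq\tau(r-1)\}.
\]
Then the map $x_{m-1}\cdots x_0\colon U\to V(m)$ factors as
\[
U\longrightarrow Z\stackrel{\pi}{\longrightarrow}V(m),
\]
where $Z$ is a complex of $\CR(m,m)$-modules in non-negative degrees, the first map is a quasi-isomorphism, $\pi$ is an $\CR(m,m)$-linear chain map, and $\CA\leq\tau(r)$ on $\pi(Z_r)$.
\end{Proposition}

The point is that the bound does not depend on $m$.

\begin{proof}
\emph{Step 1: Localization.} Let $\CR'$ be obtained from $\CR$ by adding, as twisted complexes, the cones $C_b$ of the morphisms $x_b$. The module $V$ extends to $\CR'$: the complex $V(C_b)=V(b)[1]\oplus V(b+1)$ has differential $\partial(v,w)=(-\partial v,x_bv+\partial w)$ and is filtered by the maximum of the two actions.

This complex has a contraction of shift $\leq2\eps$. Indeed, write $x=x_b$ and let $y,h,h'$ be maps of shift $\leq\eps$ with $[\partial,y]=0$, $[\partial,h]=1-yx$ and $[\partial,h']=1-xy$. Put
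\[
\kappa(v,w)=(yw-hv,\,h'w),\qquad\nu(v,w)=(0,\,(h'x-xh)v).
\]
Then $[\partial,\kappa]=1+\nu$ and $\nu^2=0$. Hence $\kappa(1-\nu)$ is the required contraction.

Following Drinfeld, \cite{Dr}, let $\CD$ be the dg category obtained from $\CR'$ by freely adjoining endomorphisms $\eta_b$ of $C_b$ of degree one, with $\partial\eta_b=\id$. We make $V$ a $\CD$-module by letting $\eta_b$ act as the above contraction. Let $F_N\CD$ be spanned by the words containing at most $N$ letters $\eta$, with $F_N=0$ for $N<0$. This is an exhaustive multiplicative filtration by subcomplexes, and $F_N\CD$ acts on $V$ with shift $\leq2\eps N$.

The cone of composition with $x_b$, as a map $\CD(0,b)\to\CD(0,b+1)$, is the contractible complex $\CD(0,C_b)$. Therefore composition with $x_{m-1}\cdots x_0$ is a quasi-isomorphism $\CD(0,0)\to\CD(0,m)$.

\emph{Step 2: A vanishing line.} We claim that, for every object $b$ of $\CR$,
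\begin{equation}\label{eq:line}
\Ho_r\big(F_N\CD(0,b)/F_{N-1}\CD(0,b)\big)=0\quad\text{when }N>2r.
\end{equation}
For $N=0$ this holds because $\CR(0,b)$ lies in non-negative degrees. For $N\geq1$, the quotient is the direct sum, over $i_1,\ldots,i_N$, of the complexes
\[
\CR'(C_{i_N},b)[1]\otimes\CR'(C_{i_{N-1}},C_{i_N})[1]\otimes\cdots\otimes\CR'(C_{i_1},C_{i_2})[1]\otimes\CR'(0,C_{i_1}).
\]
The homology of $\CR'(a,C_i)$ lies in degrees $\geq(i-a+1)/2$. For $a\leq i$ this is (S); for $a=i+1$ the complex is $\CR(a,a)$; and for $a>i+1$ it is zero. Next, for any object $X$, the complex $\CR'(C_a,X)[1]$ is an extension formed by $\CR'(a,X)$ and $\CR'(a+1,X)[1]$. Hence the homology of $\CR'(C_a,C_i)[1]$ lies in degrees $\geq(i-a+1)/2$, and that of $\CR'(C_a,b)[1]$ in degrees $\geq0$. By the K\"unneth formula, the homology of the above tensor product lies in degrees at least
\[
\frac{i_1+1}{2}+\sum_{t=1}^{N-1}\frac{i_{t+1}-i_t+1}{2}=\frac{i_N+N}{2}\geq\frac N2 .
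\]
This proves \eqref{eq:line}.

\emph{Step 3: Truncation.} We now use a form of Deligne's d\'ecalage, \cite{De}. Define a subcomplex $\CD^\flat(0,b)\subset\CD(0,b)$ by
\[
\CD^\flat(0,b)_r=\{w\in F_{2r}\CD(0,b)_r\mid\partial w\in F_{2r-2}\CD(0,b)\}.
\]
Its homology in degree $r$ is the image of $\Ho_r(F_{2r})\to\Ho_r(F_{2r+2})$. By \eqref{eq:line}, the map $\Ho_r(F_{2r})\to\Ho_r(\CD(0,b))$ is onto, and the map $\Ho_r(F_{2r+2})\to\Ho_r(\CD(0,b))$ is one-to-one. So the inclusion $\CD^\flat(0,b)\subset\CD(0,b)$ is a quasi-isomorphism.

Set $E=\CD^\flat(0,0)$ and $Y=\CD^\flat(0,m)$. Both lie in non-negative degrees, and their elements of degree $r$ act on $V$ with shift $\leq4\eps r$. By the Leibniz rule, $E$ is a dg algebra, $Y$ is an $(\CR(m,m),E)$-bimodule, and $U$ is a left $E$-submodule of $V(0)$. By Step 1, composition with $y_0=x_{m-1}\cdots x_0\in Y_0$ is a quasi-isomorphism $E\to Y$ of right $E$-modules.

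Let $Z$ be the two-sided bar construction
\[
Z=B(Y,E,U)=\bigoplus_{l\geq0}Y\otimes E[1]^{\otimes l}\otimes U.
\]
The map $v\mapsto y_0\otimes v$ is the composition of the quasi-isomorphisms $U\to B(E,E,U)$ and $B(E,E,U)\to Z$. Define $\pi$ to be $y\otimes v\mapsto yv$ for $l=0$, and zero for $l>0$. If $y\in Y_i$ and $v\in U_{r-i}$, then $\CA(yv)\leq\tau(r-i)+4\eps i\leq\tau(r)$.
\end{proof}

\subsection{Cylinders with vortices}\label{sec:cyl}

Fix $k\in\N$ and an odd prime $p=1+mk$. Set $j_a=1+ak$ for $0\leq a\leq m$, so that $j_0=1$ and $j_m=p$. Let $G=\frac1p\Z/\Z\subset S^1$. We use coordinates $z=s+it$ on the cylinder $\R\times S^1$.

For $a<b$, let $\CT(a,b)$ be the space of the following data:
\begin{itemize}
\item a number $L>0$ and an unordered collection of $b-a$ disjoint closed round disks in $(0,L)\times S^1$, whose centers $z_i$ are called \emph{vortices};
\item a smooth map $\Theta\colon\Sigma\to S^1$, where $\Sigma=(\R\times S^1)\setminus\{z_i\}$;
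\item \emph{markers} $\theta\in S^1$ and $\theta_i\in S^1$.
\end{itemize}
With $t_i=\arg(z-z_i)/2\pi$, we require that
\[
\Theta=\begin{cases}
j_a(t-\theta)&\text{for }s\leq0,\\
k(t_i-\theta_i)&\text{on the $i$th punctured disk},\\
j_bt&\text{for }s\geq L.
\end{cases}
\]
We also set $\CT(m,m)=G$, regarding $g\in G$ as the cylinder with $L=0$, $\Theta=pt$ and $\theta=g$.

To form the composition $\sigma'\circ\sigma$, rotate $\sigma$ by the marker $\theta'$ of $\sigma'$, and place its part $[0,L]\times S^1$ immediately to the left of the part $[0,L']\times S^1$ of $\sigma'$. This operation is strictly associative. In particular, $G$ acts on $\CT(a,m)$ by rotations.

For $a<b$, forgetting the markers gives a covering $\CT(a,b)\to\overline\CT(a,b)$. Its degree $j_ak^{b-a}$ is prime to $p$. For fixed $L$ and fixed disks, the admissible maps $\Theta$ form an affine space: the difference of two of them has a unique real-valued lift vanishing for $s\geq L$. Hence $\overline\CT(a,b)$ is homotopy equivalent to the space $\Conf_{b-a}$ of unordered configurations of $b-a$ points in the cylinder.

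Consider normalized smooth cubical chains with coefficients in $\F_p$, composed by taking products of cubes. For $a<b$, let $\CR(a,b)$ be the image of the transfer map from chains on $\overline\CT(a,b)$ to chains on $\CT(a,b)$. These subcomplexes are closed under composition and under the action of $G$. We adjoin units formally:
\[
\CR(a,a)=\F_p\cdot\id\quad\text{for }a<m,\qquad\CR(m,m)=\F_p\cdot\id\oplus\F_p[G].
\]
The neutral element of $G$ is thus an idempotent $\mathbf 1\neq\id$. Finally, let $x_b$ be the average of the points in one fiber of $\CT(b,b+1)\to\overline\CT(b,b+1)$. Note that $\mathbf 1x_{m-1}=x_{m-1}$.

\begin{Lemma}\label{lem:S}
The category $\CR$ has property \textup{(S)}. Furthermore, the space $\CT(b,b+1)$ is connected.
\end{Lemma}

\begin{proof}
The transfer identifies $\Ho_*(\CR(a,b))$ with $\Ho_*(\Conf_{b-a};\F_p)$ for $a\leq b$, $a<m$. Composition with $x_b$ becomes an average of maps, each of which rotates a configuration and then adds a point on the right. Rotations are homotopic to the identity. So the induced map on homology is the stabilization map $\Ho_*(\Conf_l)\to\Ho_*(\Conf_{l+1})$, $l=b-a$. For a connected open surface, this map is an isomorphism in degrees $\leq l/2$; see \cite{Mc} and \cite[Prop.\ A.1]{Seg}. This gives (S).

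Carrying a single vortex once around the cylinder changes $(\theta,\theta_1)$ by $\pm(k/j_b,\,j_b/k)$. One sees this from the model $\Theta=\arg\big(w^{j_b}(w-w_1)^k\big)/2\pi$, where $w=e^{2\pi z}$. As $j_b$ and $k$ are coprime, the monodromy is transitive on the fiber $\Z/j_b\times\Z/k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pf}

We keep the notation of Section \ref{sec:cyl} and work over $\F_p$. Set $d=2n(p-1)$, and let $P$ be the unnormalized bar resolution of $\F_p$ by free $\F_p[G]$-modules. In the next statement, $O(\delta)$ stands for $\delta$ times a constant that may depend on $p$.

\begin{Proposition}\label{prop:floer}
Let $H$ be regular, and assume that $\s_p(H^{(k)})<0$ and $\s_p(H^{(-k)})<\eps$. For every small $\delta>0$ there is a filtered $\CR$-module $V$, with $V(0)=\CF(H)$ and $\Ho_*(V(b))\cong\QH_*$ for all $b$, which has the following properties.
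\begin{itemize}
\item[(i)] Each $x_b$ acts as an $(\eps+O(\delta))$-equivalence inducing the identity on $\QH_*$.
\item[(ii)] There is a $G$-invariant chain map $\lambda\colon V(m)\to\Lambda$ of degree $-d$ and of shift at most $p\,\s_p([\pt],\bar H)+O(\delta)$.
\item[(iii)] There is a $G$-equivariant chain map $\upsilon\colon P\to V(m)$ sending the generator of $\Ho_0(P)$ to $[M]$, such that the cocycle $\lambda\upsilon|_{P_d}$ represents a non-zero element of $\Ho^d(G;\F_p)\subset\Ho^d(G;\Lambda_0)$.
\end{itemize}
\end{Proposition}

Here $\Lambda_0$ is the degree-zero part of $\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Both sides of \eqref{eq:c} are continuous in $H$, so we may assume that $H$ is regular. Fix $\eps>\gamma(\varphi^k)$. Adding a constant to $H$ does not change $\s(H)-\s(H^{(k)})/k$. We can therefore arrange that
\[
\gamma\big(\varphi^k\big)-\eps<\s\big(H^{(k)}\big)<0,
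\]
and then $\s(H^{(-k)})<\eps$ by Lemma \ref{lem:std}(i). We will show that
\begin{equation}\label{eq:goal}
\s(H)\leq8n\eps .
\end{equation}
This gives $\s(H)-\s(H^{(k)})/k\leq8n\eps+(\eps-\gamma(\varphi^k))/k$, and \eqref{eq:c} follows as $\eps\to\gamma(\varphi^k)$.

There are constants $B>0$ and $r_0\in\N$, depending on $H$ but not on the ground field, such that:
\begin{itemize}
\item[(a)] every chain in $\CF_r(H)$ with $r\geq r_0$ has action at most $B$;
\item[(b)] the class $[M]$, and every class in $\HF_r(H)$ with $r>0$, is represented by a cycle of action at most $B$;
\item[(c)] every exact cycle $v$ bounds a chain of action at most $\CA(v)+B$.
\end{itemize}
For (a), fix cappings of the finitely many contractible orbits, take $r_0$ greater than their degrees, and use \eqref{eq:N}. For (b), note that by \eqref{eq:N} the classes in question have non-positive action in $\QH_*$, and the shift of the PSS map is bounded in terms of $\max|H|$. Property (c) is the bound on the boundary depth by the Hofer norm, \cite{Us:depth}.

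By Dirichlet's theorem, there are arbitrarily large primes $p=1+mk$. By Lemma \ref{lem:std}(iii), Proposition \ref{prop:floer} applies when $p$ is large. Let $\eps'=\eps+O(\delta)$ be the constant from its part (i), and apply Proposition \ref{prop:alg} with
\[
\tau(r)=B\big(1+\min\{r,r_0\}\big)+4\eps'r .
\]

The map $\Ho_r(U)\to\HF_r(H)$ is one-to-one. Indeed, a cycle in $U_r$ which is exact in $\CF(H)$ bounds a chain in $U_{r+1}$, by (c) if $r<r_0$ and by (a) if $r\geq r_0$. By (b), this map is onto for $r>0$, and its image contains $[M]$. Consequently, $\pi_*\colon\Ho_r(Z)\to\Ho_r(V(m))\cong\QH_r$ has the same properties.

Since $\mathbf 1x_{m-1}=x_{m-1}$, the idempotent $\mathbf 1$ acts as the identity on $\Ho_*(V(m))$, and hence on $\Ho_*(Z)$. Thus $\mathbf 1Z$ and $\mathbf 1V(m)$ are complexes of $G$-modules with the same homology as $Z$ and $V(m)$. Let $V^+\subset\mathbf 1V(m)$ be the subcomplex spanned by all chains of positive degree and by the cycles of degree zero whose classes lie in the image of $\pi_*$. Then $\pi\colon\mathbf 1Z\to V^+$ is an equivariant quasi-isomorphism, and $\upsilon$ takes values in $V^+$. As $P$ is free and bounded below, there is an equivariant chain map $\xi\colon P\to\mathbf 1Z$ such that $\pi\xi$ is equivariantly homotopic to $\upsilon$.

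By Proposition \ref{prop:floer}(iii), there is $y\in P_d$ which projects to a cycle in $\F_p\otimes_GP$ and satisfies $\lambda\upsilon(y)=1$. Since $\lambda$ is invariant, we also have $\lambda\pi\xi(y)=1$. The element $\pi\xi(y)$ has action at most $\tau(d)$, while $\CA(1)=0$. Proposition \ref{prop:floer}(ii) now gives
\[
0\leq\tau(d)+p\,\s_p([\pt],\bar H)+O(\delta).
\]
Letting $\delta\to0$ with $p$ fixed, we obtain
\[
-p\,\s_p([\pt],\bar H)\leq B(1+r_0)+8n\eps(p-1).
\]
Divide by $p$ and let $p\to\infty$. By Lemma \ref{lem:std}(iii), $-\s([\pt],\bar H)\leq8n\eps$, and \eqref{eq:goal} follows from Lemma \ref{lem:std}(ii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:floer}}\label{sec:floer}

We use the standard construction of Floer operations from families of surfaces, with data chosen inductively as in \cite[Sect.\ 9]{Se:book}; cf.\ \cite{AGV}. What requires attention is the control of the action. Signs are the usual Koszul signs and play no role in the estimates.

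\emph{Step 1: Floer data.} For each $j\in\{j_0,\ldots,j_m,\pm k,-1\}$, choose a regular Hamiltonian $K_j$ with $\max|K_j-H^{(j)}|<\delta/(p+m+2)$, taking $K_1=H$. Set $W_a=\CF(K_{j_a})$. When $\delta$ is small, there are cycles $e_\pm\in\CF_0(K_{\pm k})$ representing $[M]$, with
\[
\CA(e_+)\leq0,\qquad\CA(e_-)\leq\eps .
\]
Fix also a cycle $\beta\in\CF_{-2n}(K_{-1})$ representing $[\pt]$, with $\CA(\beta)\leq\s_p([\pt],\bar H)+2\delta$.

On a surface $(\Sigma,\Theta)$ from Section \ref{sec:cyl}, we regard the end $s=+\infty$ as the output and all other ends as inputs. A \emph{Floer datum} is a function $F\colon\Sigma\times M\to\R$ such that $F\,d\Theta=K_j\,dt$ near infinity in each end. Here $j$ is the winding number of $\Theta$ in that end, and $t$ is its angular coordinate measured from the marker. The Floer equation is
\[
(du-X_F\otimes d\Theta)^{0,1}=0 .
\]
By the energy identity, for any solution the action of the output exceeds the sum of the actions of the inputs by at most the \emph{curvature}
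\[
\int_\Sigma\max_M|d_\Sigma F\wedge d\Theta| .
\]
The curvature is a convex function of $F$, and it is additive under gluing. It vanishes for $F(z,\cdot)=H_{\Theta(z)}$, which has the form $H^{(j)}dt$ in the ends. Interpolating from $H^{(j)}$ to $K_j$ in the ends, we obtain on every surface a Floer datum of curvature less than $\delta$.

\emph{Step 2: Operations.} Let $\sigma_1,\ldots,\sigma_l$ be smooth cubes in the spaces $\CT$, composable in the order $\sigma_1\circ\cdots\circ\sigma_l$. Inserting necks of lengths in $[0,\infty]$ between consecutive cylinders gives a family of possibly broken surfaces over the cube
\[
\sigma_1\times\cdots\times\sigma_l\times[0,\infty]^{l-1}.
\]
This cube has three kinds of faces. On a face of the first kind, one of the $\sigma_i$ is replaced by its face. On a face of the second kind, a neck has length zero, and we get the family of the shorter string containing $\sigma_i\circ\sigma_{i+1}$. On a face of the third kind, a neck is infinite, and we get the product of the families of two substrings.

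We choose Floer data on all these families by induction on the dimension of the cube. The data must agree on the faces with those already chosen, be given by gluing near the faces of the third kind, and be pulled back from the smaller family when some $\sigma_i$ is degenerate. We also require the curvature to be less than $l\delta$. The data on the faces satisfy this bound, and by convexity they extend to the whole cube subject to it.

A small generic perturbation of the extension makes the parametrized moduli spaces regular, since $F$ can be varied freely on an open set where $d\Theta\neq0$. It also makes the solutions in the moduli spaces of dimension $\leq1$ miss all holomorphic spheres, which sweep out a set of codimension at least four. These spheres have $c_1=0$, so bubbling does not change the index of the principal component. Hence, as in \cite{HS}, no bubbling occurs in dimension $\leq1$, whatever the dimension of the cube.

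Count rigid solutions, with $e_+$ inserted at every vortex. As $e_+$ has even degree, the order of the vortices is immaterial. We obtain maps
\[
\Phi[\sigma_1|\cdots|\sigma_l]\colon W_a\to W_b
\]
of degree $\sum\dim\sigma_i+l-1$ and shift $\leq l\delta$, which vanish when some $\sigma_i$ is degenerate. Since $\partial e_+=0$, the ends of the one-dimensional moduli spaces give
\begin{multline*}
\big[\partial,\Phi[\sigma_1|\cdots|\sigma_l]\big]=\sum_i\pm\Phi[\cdots|\partial\sigma_i|\cdots]+\sum_i\pm\Phi[\cdots|\sigma_i\circ\sigma_{i+1}|\cdots]\\
+\sum_i\pm\Phi[\sigma_1|\cdots|\sigma_i]\,\Phi[\sigma_{i+1}|\cdots|\sigma_l].
\end{multline*}
In other words, $W$ is an $A_\infty$-module over the category $\overline\CR$ obtained from $\CR$ by removing the adjoined units.

Let $V$ be the bar construction of this module. Thus $V(b)$ is the direct sum of tensor products spanned by the expressions
\[
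\sigma_0[\sigma_1|\cdots|\sigma_l]v,\qquad l\geq0,
\]
where $\sigma_0$ is a morphism of $\CR$ with target $b$, the other $\sigma_i$ are morphisms of $\overline\CR$, and $v\in W_a$ for the source $a$ of $\sigma_l$. We assign to this expression the action $\CA(v)+l\delta$. Then the bar differential does not increase the action, and $\CR$ acts strictly, by composition with $\sigma_0$, with shift $\leq0$. Since no morphism of $\overline\CR$ has target $0$, we have $V(0)=W_0=\CF(H)$.

The inclusion $\iota\colon W_b\to V(b)$, $v\mapsto\id[\,]v$, is a $\delta$-equivalence. Its left inverse $\rho$ sends $\sigma_0[\sigma_1|\cdots]v$ with $\sigma_0\in\overline\CR$ to $\pm\Phi[\sigma_0|\sigma_1|\cdots]v$, and kills $\id[\sigma_1|\cdots]v$ for $l\geq1$. The homotopy between $\iota\rho$ and the identity moves $\sigma_0$ inside the bracket. Moreover, $\rho x_b\iota=\Phi[x_b]$.

\emph{Step 3: Proof of \textup{(i)}.} By Lemma \ref{lem:S}, all points of $\CT(b,b+1)$ define the same map $W_b\to W_{b+1}$, up to a homotopy of shift $\leq\delta$. This map is the pair-of-pants product with $e_+$. It is therefore homotopic, with the same bound, to the average $\Phi[x_b]$, and it induces the identity on $\QH_*$. Likewise, a cylinder with one vortex of winding number $-k$ defines the product with $e_-$. This is a map $W_{b+1}\to W_b$ of shift $\leq\eps+\delta$, and it is independent of the markers up to homotopy for the same reason.

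These two maps are homotopy inverse by the usual interleaving argument; cf.\ \cite{KS}. Namely, letting the two vortices collide shows that either composition is homotopic to the product with a cycle $e_+\cdot e_-$ in the Floer complex of a regular Hamiltonian $O(\delta)$-close to zero. The homotopy has shift $\leq\eps+O(\delta)$. The cycle $e_+\cdot e_-$ represents $[M]$ and has action $\leq\eps+O(\delta)$, and the boundary depth of this complex is $O(\delta)$. Hence $e_+\cdot e_-$ differs from the PSS unit by the boundary of a chain of action $\leq\eps+O(\delta)$. The product with the PSS unit is homotopic to the identity with shift $O(\delta)$. Transporting these maps and homotopies to $V$ by $\iota$ and $\rho$ proves (i).

\emph{Step 4: Proof of \textup{(ii)}.} Let $S_+$ be the cylinder with the end $s=+\infty$ filled in, and with $p$ punctures at the points $(1,g)$, $g\in G$. Equip it with a $G$-invariant map $\Theta$ which equals $pt$ for $s\leq0$, is constant for $s\geq2$, and has the standard form with winding number $-1$ near each puncture. We treat all ends of $S_+$ as inputs.

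Add to $\CT$ a last object $*$. The morphisms from $a$ to $*$ are the surfaces $S_+\circ\sigma$, with $\sigma\in\CT(a,m)$, considered up to rotation of the whole surface by $G$. This action of $G$ is free, because it moves the marker $\theta$. By definition, $S_+\circ g\circ\sigma=S_+\circ\sigma$ for $g\in G$.

Extend the choices of Step 2 to strings with target $*$, and insert the even cycle $\beta$ at the $p$ new punctures. There is no output, so the operations take values in $\Lambda$. Set
\[
\lambda\big(\sigma_0[\sigma_1|\cdots|\sigma_l]v\big)=\pm\Phi[S_+\circ\sigma_0|\sigma_1|\cdots|\sigma_l]v .
\]
By the relations of Step 2, $\lambda$ is a chain map, and it is $G$-invariant by construction. Its degree is $2n-2np=-d$, and its shift is at most $p\CA(\beta)+\delta$. This proves (ii).

\emph{Step 5: Proof of \textup{(iii)}.} Let $S_-$ be the cylinder with $\Theta=pt$ and with the end $s=-\infty$ filled in. Floer data on $S_-$ are required to vanish near the added point, and no bound on their curvature is imposed. We have $g\circ S_-=S_-$. Choosing data for the strings $g_1,\ldots,g_l,S_-$ as before, we obtain chains $\Phi[g_1|\cdots|g_l|S_-]\in(W_m)_l$. Define
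\[
\upsilon\big(g_0[g_1|\cdots|g_l]\big)=\sum_{i=0}^l\pm g_0[g_1|\cdots|g_i]\,\Phi[g_{i+1}|\cdots|g_l|S_-].
\]
This is an equivariant chain map $P\to V(m)$, and $\Phi[S_-]$ is the PSS cycle representing $[M]$.

It remains to identify $\lambda\upsilon$. This is the familiar computation of the Steenrod power of the point class, cf.\ \cite{Se:pants, SZ, Wi}, and we carry it out in the present model.

Consider the cube $[0,\infty]^{d+1}$ of neck lengths for the string $S_+,g_1,\ldots,g_d,S_-$. The value of $\lambda\upsilon$ on $[g_1|\cdots|g_d]$ is the count of solutions over those faces of this cube on which some neck is infinite. The union of these faces is a $d$-simplex. Along the loci where a neck has length zero, these simplices are glued together as in the bar construction of $BG$. Now make the necks finite, moving from the locus where the longest neck is infinite to the locus where it has length one. This shows that $\lambda\upsilon$ is cohomologous to the count of solutions in the family
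\[
EG\times_GS\longrightarrow BG .
\]
Here $S=S_+\circ S_-$ is a sphere with $p$ punctures, $G$ acts on it by rotations, and $\beta$ is inserted at every puncture.

By the usual cobordism argument, the resulting class in $\Ho^d(G;\Lambda_0)$ does not depend on the Hamiltonian term of the equation. It depends only on the homology class of $\beta$, because $\beta\mapsto\beta^{\otimes p}$ is well defined as a map from homology to $G$-equivariant homology. So we may take $\beta$ to be the PSS cycle counting planes through a generic point $x\in M$. Glue these planes to the punctures and deform the Hamiltonian term to zero. The class becomes the equivariant count of $J$-holomorphic spheres sending all $p$ marked points to $x$.

No non-constant sphere passes through $x$, so the only such stable map is the constant one. The linearized Cauchy--Riemann operator at this map is onto, with kernel $T_xM$. Hence, with the point constraints imposed, the obstruction space is $(T_xM)^p/T_xM$. As a representation of $G$, it is the sum of $n$ copies of each non-trivial character. The count equals its Euler class, which is
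\[
\big((p-1)!\,\chi^{p-1}\big)^n=(-1)^n\chi^{n(p-1)}\in\Ho^d(G;\F_p),
\]
where $\chi$ generates $\Ho^2(G;\F_p)$. This class is non-zero, which completes the proof of Proposition \ref{prop:floer}, and hence of Theorem \ref{thm:main}.\qed

\subsection{Further remarks}

\begin{Remark}\label{rmk:hyp}
Some condition such as \eqref{N} is necessary, as the rotations of $S^2$ show. For the sphere, properties (a) and (b) in Section \ref{sec:pf} fail, since recapping raises the degree and the action simultaneously.

Weak monotonicity serves to rule out holomorphic spheres with negative Chern number, so that the operations of Section \ref{sec:floer} can be defined over $\F_p$ by classical transversality. The only manifolds in the conjecture which it excludes are the negative monotone ones with minimal Chern number at most $n-3$. To treat them by our method, one would need to extend the integral Floer theory of Bai and Xu, \cite{BX}, to the families of surfaces used here. We have not done this, and that case remains open. We also do not address the second part of the conjecture in \cite{CGG}, which concerns $\CP^n$.
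\end{Remark}

\begin{Remark}
Since the argument lets $p\to\infty$, it gives \eqref{eq:gamma} over $\Q$, which is the setting of \cite{CGG}. It does not give the inequality over a fixed field of positive characteristic, whereas the results of \cite{AlS} for surfaces allow arbitrary coefficients. We have no reason to think that the constant $16n+1$ is sharp, and we do not know whether it can be chosen independent of the dimension.
\end{Remark}

\end{document}
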